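\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\partial}
\newcommand{\gd}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\half}{\frac12}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Dir}{\mathrm{Dir}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Uniformly bounded complementary series]{Uniformly bounded complementary series for hyperbolic groups}
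\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complementary series of uniformly bounded Hilbert representations for every non-elementary hyperbolic group, over the whole interval $[0,1]$ and with a bound independent of the parameter. They are boundary representations of a metric that can be taken arbitrarily close to any given one. The endpoint of the construction yields a proper cocycle, which proves Shalom's conjecture. For a prescribed CAT($-1$) metric we show that the series is always unitary near $\half$, but can fail to be uniformly bounded near $1$.
\end{abstract}

\maketitle

{\tiny \textbf{Key words:} Boundary representations, complementary series, uniformly bounded representations, Shalom's conjecture.\\
2020 Mathematics Subject Classification: 20F67, 22D12, 37A46}

\section{Introduction}

The spherical complementary series of a rank one Lie group run from a tempered representation towards the trivial one. For a discrete negatively curved group $G$ this picture raises three questions.
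\begin{enumerate}
\item Does the boundary action always produce such a path of representations on Hilbert spaces?
\item What lies at the end of the path when $G$ has property (T)?
\item Which part of the path is unitary?
\end{enumerate}

Free groups were treated by Fig\`a-Talamanca and Picardello \cite{FP} and by Pytlik and Szwarc \cite{PS}. The tempered end of the path was studied by Bader and Muchnik \cite{BM} and by Garncarek \cite{Gar}. Boucher \cite{Bou} constructed a unitary path for convex-cocompact CAT($-1$) groups whose distance is conditionally negative; see also \cite{BP,Bou2}. That hypothesis forces the Haagerup property. In general one can only hope for uniformly bounded representations, as found by Cowling \cite{Cow} for $Sp(n,1)$, and their existence for all negatively curved groups is recorded as a conjecture in \cite{Bou}. Boucher and \v{S}pakula \cite{BS} obtained them for $|s-\half|<1/D$, where $D$ is the dimension of a visual metric. In this paper we reach the whole interval for every hyperbolic group.\\

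Let $G$ be a non-elementary hyperbolic group. Let $\cM(G)$ be the set of left-invariant hyperbolic pseudo-metrics on $G$ that are quasi-isometric to a word metric. It contains the orbit metric of every convex-cocompact CAT($-1$) action. A strongly hyperbolic $d\in\cM(G)$ has a critical exponent $\gd$, a Gromov product $\langle\cdot,\cdot\rangle$ and a Patterson--Sullivan probability $\mu$ on $\dd G$. As in \cite{Bou}, $\cF_s$ is the space $\cC(\dd G)$ with the action
$$\pi_s(g)\vp(\xi)=\Big[\frac{dg\mu}{d\mu}(\xi)\Big]^s\vp(g^{-1}\xi).$$
For $\half<s\le1$ the operator and the form
$$\cI_s\vp(x)=\int\vp(\eta)e^{2(1-s)\gd\langle x,\eta\rangle_e}d\mu(\eta),\qquad Q_s(\vp,\vp')=\int\cI_s\vp\,\ol{\vp'}\,d\mu$$
are respectively an intertwiner $\cF_s\to\cF_{1-s}$ and an invariant Hermitian form.\\

{\bf Theorem 1.}
\textit{Let $d_0\in\cM(G)$ and $\e>0$. There are a strongly hyperbolic metric $d\in\cM(G)$ and constants $C,M$ such that $|d-d_0|\le\e d_0+C$ and the following holds. For every $\half<s<1$ the space $\cF_s$ carries a continuous Hilbertian seminorm, with separated completion $\cH_s$, such that}
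\begin{enumerate}
\item \textit{$\|\pi_s(g)\|_{\cH_s\to\cH_s}\le M$ for all $g\in G$;}
\item \textit{$Q_s(v,w)=(J_sv,w)_{\cH_s}$ for a self-adjoint unitary operator $J_s$.}
\end{enumerate}

\medskip
If $\cI_s$ is positive then $J_s$ is the identity, and $\cH_s$ is Boucher's unitary representation. Let $\cH_1$ be the trivial representation, and let $\cH_\half=L^2(\dd G,\mu)$ with scalar product $Q_\half$. For $s>\half$ let $\cH_{1-s}$ be the completion of $\cI_s\cF_s\subset\cF_{1-s}$ for the norm transported from $\cH_s$. By (2), the $L^2$ pairing identifies $\cH_{1-s}$ with the dual of $\cH_s$. These representations have the properties required of a complementary series.\\

{\bf Theorem 2.}
\textit{For the metric of Theorem 1 and $s,s'\in[0,1]$:}
\begin{enumerate}
\item \textit{$\cH_s$ is irreducible;}
\item \textit{$\cH_s$ and $\cH_{s'}$ are similar if and only if $s'\in\{s,1-s\}$;}
\item \textit{$\pi_s$ extends continuously to $C^*_r(G)$ if and only if $s=\half$;}
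\item \textit{for $\vp,\vp'\in\cC(\dd G)$ and $g\in G$, the coefficient $Q_s(\pi_s(g)\vp,\vp')/Q_s(\one,\one)$ is continuous in $s\in[\half,1]$.}
\end{enumerate}

\medskip
Shalom conjectured that every hyperbolic group has a proper uniformly Lipschitz affine action on a Hilbert space \cite[Conjecture 35]{Now}. Nishikawa \cite{Nis} proved this for $Sp(n,1)$ and its lattices. Gartland and Zheng \cite{GZ} recently obtained such actions on $\ell^p$ for $p<q/(q-1)$, where $q$ is the conformal dimension of $\dd G$. Elementary groups are amenable, so the endpoint of our construction settles the conjecture.\\

{\bf Theorem 3.}
\textit{The group $G$ has a uniformly bounded representation on a Hilbert space with a cocycle $b$ such that $\|b(g)\|^2$ is comparable to the word length of $g$.}\\

One would like to take $d=d_0$ in Theorem 1 when $d_0$ comes from a CAT($-1$) space. This is possible near $s=\half$, even with unitary representations, but not on the whole interval.\\

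{\bf Theorem 4.}
\begin{enumerate}
\item \textit{For every strongly hyperbolic $d\in\cM(G)$ there is $s_0>\half$ such that $\cI_s$ is positive and injective on $L^2(\dd G,\mu)$ for $\half<s<s_0$.}
\item \textit{There is a cocompact lattice $G<SO(19,1)$ and a $G$-invariant CAT($-1$) Riemannian metric of class $C^2$ on $\mathbb H^{19}$ with the following property. For $1-\frac1{8\gd}<s<1$, neither $g\mapsto\int\pi_s(g)\one\,d\mu$ nor $g\mapsto Q_s(\pi_s(g)\one,\one)$ is a coefficient of a uniformly bounded Hilbert representation.}
\end{enumerate}

\medskip
Boyer and Picaud \cite{BP} suspected that $\cI_s$ is positive on an initial interval, and part (1) confirms this. The lattice in part (2) has the Haagerup property, so (2) also disproves the conjecture of \cite{Bou} that the operators $\cI_s$ are positive whenever the trivial representation is not isolated. We do not determine the exact set of parameters for which $\cI_s$ is positive.

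Our construction combines two known mechanisms. The first is the exponential mixing of Mineyev's flow \cite{Min,MY}. The flow is also used in \cite{AL}, and the norms of \cite{GZ} are built from the Green operator of a similar Markov chain with one fixed target. The second is the finiteness of cone types \cite{Can}. Finiteness arguments of this kind underlie Lafforgue's representations of polynomial growth \cite{Laf} and Ozawa's Schur multipliers \cite{Oza}. The new step is to test a measure against the hitting probabilities of the flows towards \emph{all} targets. Only finitely many such functions occur at each vertex, so the resulting norm is Hilbertian.

\subsection{Outlines}
Section \ref{sec:prelim} collects background. Section \ref{sec:flow} introduces the flow and constructs the metric $d$. Theorems 1 and 3 are proved in Section \ref{sec:unif}. The estimates of Section \ref{sec:coef} give Theorem 2 in Section \ref{sec:prop}. Section \ref{sec:given} proves Theorem 4.

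\subsection{Notations and conventions}
We write $a\preceq b$ for $a\le Cb$, $a\asymp b$ for $a\preceq b\preceq a$, and $a\simeq b$ for $|a-b|\le C$. Constants may depend on $G$, on the metrics, on parameters that have been fixed, and on any displayed subscript. The letter $\theta$ denotes a constant in $(0,1)$, which we increase finitely many times. The indicator function of a point $y$ is $\one_y$, the Dirac mass at $y$ is $\Dir_y$, and $\lambda_G$ is the regular representation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic metrics}
Fix a word distance $|x-y|$, put $|x|=|x-e|$, and let $(x|z)_y$ be its Gromov product. Choose an integer $\ka\ge1$ such that
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\ka$$
and every geodesic $[x,z]$ has a vertex within $(x|z)_w+\ka$ of $w$. We use the identities $(x|z)_y+(y|z)_x=|x-y|$ and
\begin{equation}\label{eq:base}
(x|z)_u=|u-y|+(x|z)_y-(x|u)_y-(z|u)_y.
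\end{equation}
The \emph{tube} $\cT_K(x,z)=\{y:(x|z)_y\le K\}$ lies within $K+\ka$ of a geodesic. It therefore meets each ball of radius $r$ in $O_K(1+r)$ points.

Every $d\in\cM(G)$ is \emph{coarsely additive}: $d(x,z)\simeq_K d(x,y)+d(y,z)$ for $y\in\cT_K(x,z)$. Its Gromov product is comparable to $(\cdot|\cdot)$ up to additive and multiplicative constants \cite{BHM}. It is \emph{strongly hyperbolic} if for some $\beta>0$ all the kernels $e^{-\beta\langle\cdot,\cdot\rangle_w}$ satisfy the triangle inequality. The Gromov product then extends continuously to $\ol G=G\cup\dd G$. CAT($-1$) spaces are strongly hyperbolic with $\beta=1$ \cite{NS}.

For a left-invariant symmetric kernel $d$ on $G$ consider the condition
\begin{equation}\tag{H}\label{H}
|d(x,z)-d(x',z)-d(x,z')+d(x',z')|\preceq\theta^{(z|z')_x}\quad\text{when }|x-x'|=1.
\end{equation}
The next lemma is a variant of a criterion from \cite{NS}.

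\begin{lem}\label{lem:H}
A strongly hyperbolic $d\in\cM(G)$ satisfies \eqref{H}. Conversely, a kernel satisfying \eqref{H} is Lipschitz in each variable and coarsely additive. If it is also a metric quasi-isometric to the word metric, it is strongly hyperbolic.
\end{lem}
\begin{proof}
The left side of \eqref{H} is $2|\langle x',z\rangle_x-\langle x',z'\rangle_x|$. Both products are bounded, so strong hyperbolicity bounds it by $Ce^{-\beta\langle z,z'\rangle_x}$.

Conversely, $z'=x$ gives the Lipschitz bound. For arbitrary $x,x'$, summation bounds the left side of \eqref{H} by $C\sum_{u\in[x,x']}\theta^{(z|z')_u}$. Taking $x'=z'\in[x,z]$ gives coarse additivity. Now take four points, and let $r$ be the length of the central segment of an approximating tree in the Cayley graph. Let $S_1\ge S_2\ge S_3$ be the three sums of opposite $d$-distances. Coarse additivity gives $S_1-S_2\preceq1$ and $S_1-S_3\preceq1+r$. For large $r$ the summed estimate gives $S_1-S_2\preceq\theta^r$. Hence for small $\beta$
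$$1-e^{-\beta(S_1-S_2)/2}\le\tfrac\beta2(S_1-S_2)\le e^{-\beta(S_1-S_3)/2},$$
which is strong hyperbolicity.
\end{proof}

\subsection{Patterson--Sullivan measures}\label{sub:PS}
Let $d\in\cM(G)$ be strongly hyperbolic. We use the following facts.

The measure $\mu$ is ergodic, and $\frac{dg\mu}{d\mu}(\xi)=e^{\gd(2\langle g,\xi\rangle_e-d(e,g))}$. For $x\in\ol G$ and $r\ge0$,
\begin{equation}\label{eq:shadow}
\mu\{\xi:\langle x,\xi\rangle_e\ge r\}\preceq e^{-\gd r},
\end{equation}
with $\asymp$ when $x\in\dd G$ \cite{Coo,BHM,NS}. The $L^2$ adjoint of $\pi_s(g)$ is $\pi_{1-s}(g^{-1})$. For $\half<s\le1$ the operator $\cI_s$ maps $\cC(\dd G)$ into $\cC(\ol G)$, and $\cI_s\one\asymp(2s-1)^{-1}$ on $\dd G$ uniformly in $s$ \cite{Bou,BP}.

For a large fixed $R_0$ put $A_n=\{g:|d(e,g)-n|\le R_0\}$. Then $|A_n|\asymp e^{\gd n}$ and $\|\lambda_G(\one_{A_n})\|\preceq ne^{\gd n/2}$. There are probabilities $\nu_n\preceq e^{-\gd n}$ on $A_n$ whose images under $g\mapsto(g,g^{-1})$ converge weakly to $\mu\otimes\mu$ on $\ol G\times\ol G$. The representation $\pi_\half$ on $L^2(\mu)$ is irreducible and weakly contained in $\lambda_G$. See \cite[Sections 2 and 3]{BG} and \cite{Gar}.

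\section{Flows and metrics of finite rank}\label{sec:flow}

\subsection{The flow towards a point}
Put $L=10\ka$. For $a\in G$ define a Markov chain on $G$, stopped at $a$, as follows. From $z\ne a$ it jumps to a uniformly chosen point of the non-empty set
$$\{u:|u-a|=jL,\ (a|z)_u\le\ka\},\qquad j=\max\{0,\lfloor|z-a|/L\rfloor-1\}.$$
Let $p^a(z,u)$ be the transition probabilities, with $p^a(a,\cdot)=0$. Jumps have length at most $3L$. They reduce the distance to $a$ by at least $L$, except when $|z-a|<L$. The chain from $z$ visits each sphere about $a$ of radius $jL\le|z-a|-L$ exactly once.

Let $\phi^a_y(z)$ be the probability that the chain from $z$ visits $y$, time zero included. Thus $\phi^a_a=\one$, and $\phi^a_y=\one_y$ if $L$ does not divide $|y-a|$. Conditioning on the step that reaches $y$ gives
\begin{equation}\label{eq:refine}
\phi^a_y=\one_y+\sum_up^a(u,y)\phi^a_u.
\end{equation}

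\begin{lem}\label{lem:flow}
\begin{enumerate}
\item For $K\ge2\ka$ and $o\in G$, the chain never leaves $\cT_K(a,o)$. In particular $\phi^a_y(z)\neq0$ implies $(a|z)_y\le2\ka$.
\item For each $y$ the set of functions $\{\phi^a_y:a\in G\}$ is finite.
\item $|\phi^a_y(z)-\phi^a_y(z')|\preceq\theta^{(z|z')_y}$ for all $a,y,z,z'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $v\in\cT_K(a,o)$ and let $u\neq a$ be a successor of $v$. Since $|v-a|\ge|u-a|+L$,
$$(o|u)_a\ge\min\{|v-a|-K,\ |u-a|-\ka\}-\ka\ge|u-a|-K.$$
This says $(a|o)_u\le K$. For the second assertion take $o=z$.

(2) Put $K=3L+2\ka$, $R=K+2\ka$ and $h_a=|a-\cdot|-|a-y|$. There are finitely many possibilities for the restriction of $h_a$ to the ball of radius $R$ about $y$ and for $|a-y|$ modulo $L$. Suppose that $a,a'\ne y$ have the same data.

We claim that $h_a(w)=h_{a'}(w)$ whenever $(a|w)_y\le K$. We may assume $|w-y|>R$. Take $p\in[y,w]$ with $|p-y|=R$. Then $(a'|p)_y=(a|p)_y\le K$, so hyperbolicity gives $(a'|w)_y\le K+\ka$. Both $[a,w]$ and $[a',w]$ therefore meet the ball. So $h_a(w)$ and $h_{a'}(w)$ both equal $\min_{|v-y|\le R}(h_a(v)+|v-w|)$.

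Let $z\neq y$ be a vertex of a trajectory towards $a$ that later visits $y$. Then $h_a(z)\ge L$. The successors of $z$ are determined by $|a-y|$ modulo $L$ and by $h_a$ on the $3L$-ball about $z$. By (1) the claim applies on that ball. Each trajectory ending at $y$ thus has the same probability for $a$ and $a'$, and $\phi^a_y=\phi^{a'}_y$.

(3) We may assume that $\phi^a_y(z)\ne0$ and that $n=(z|z')_y>3\ka$. Then $(a|z')_y\le3\ka$, and \eqref{eq:base} gives $(z|z')_a\ge|a-y|+n-5\ka$. Suppose $(j+2)L\le(z|z')_a$, and let $u,u'$ be positions of the two chains at distance $(j+1)L$ from $a$. By (1), $(u|u')_a\ge(j+1)L-4\ka\ge jL$. Hence the point of $[a,u]$ at distance $jL$ from $a$ is a common successor of $u$ and $u'$.

Run the chains independently until they meet, and together afterwards. At each such step they meet with probability bounded below. At least $n/L-C$ of these steps have $jL\ge|a-y|$. If the chains meet during one of them, then both or neither visit $y$.
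\end{proof}

\subsection{Cells}
A \emph{cell} at $y$ is a pair $c=(y,\phi)$ with $\phi=\phi^a_y$ for some $a$. Put
$$S_c=\{z:\phi(z)\ne0\},\qquad B_c=\{x:(x|z)_y\le3\ka\text{ for all }z\in S_c\}.$$
We say that $c$ is \emph{outgoing from} $x$ if $x\in B_c$. The pairs $(y,\one)$ and $(y,\one_y)$ are cells, and the latter is outgoing from every point. Always $a,y\in B_c$, and Lemma \ref{lem:flow}(1) with hyperbolicity gives
\begin{equation}\label{eq:out}
(a|x)_y>3\ka\ \Longrightarrow\ x\in B_c.
\end{equation}
The group acts freely on cells with finitely many orbits. So the target $a$ of a cell can always be chosen with $|a-y|\preceq1$.

Once $a$ is chosen, the \emph{subcells} of $c$ are the cells $(u,\phi^a_u)$ and $(u,\one_u)$ with $u\in S_c$. A subcell $c'$ at $u$ satisfies
\begin{equation}\label{eq:sub}
S_{c'}\subset S_c,\qquad B_c\subset B_{c'},\qquad (z|u)_y\ge|u-y|-3\ka\quad(z\in S_{c'}).
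\end{equation}
This is clear if $c'=c$ or $c'=(u,\one_u)$. Otherwise $|u-y|\ge L$. For $x\in B_c$, \eqref{eq:base} then gives $(x|a)_u\ge L-5\ka>3\ka$, so $x\in B_{c'}$ by \eqref{eq:out}. The last inequality follows from $y\in B_{c'}$.

Given $a$ and $o$, put $N=\cT_{3\ka}(a,o)$. For $v\in N$ let $\chi_v(z)$ be the probability that $v$ is the first point of $N$ visited by the chain from $z$. The chain never leaves $N$, so
\begin{equation}\label{eq:chi}
\chi_v=\one_v+\sum_{u\notin N}p^a(u,v)\phi^a_u,\qquad \phi^a_y=\sum_{v\in N}\phi^a_y(v)\chi_v\quad(y\in N).
\end{equation}
In particular $\sum_v\chi_v=\one$. By \eqref{eq:out}, each $\chi_v$ is a combination, with coefficients in $[0,1]$, of boundedly many cells that are outgoing from $o$ and based within $3L$ of $v$.

\subsection{Metrics of finite rank}

\begin{defn}
A rectangle $B\times S\subset G\times G$ is \emph{separated} if $(\cdot|\cdot)_e$ is bounded on it. A kernel on $G$ has \emph{finite rank} if its restriction to every separated rectangle is a matrix of finite rank.
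\end{defn}

Let $\cR$ be the algebra of real functions $\alpha$ on $G$ such that $|\alpha(z)-\alpha(z')|\preceq_\alpha\theta^{(z|z')_e}$ and the kernel $\alpha(y^{-1}z)$ has finite rank.

\begin{lem}\label{lem:R}
Every $\phi^e_u$ and every $\one_u$ belongs to $\cR$.
\end{lem}
\begin{proof}
The kernel $\one_u(y^{-1}z)$ has finite support on a separated rectangle. For $\phi^e_u$ the H\"older bound is Lemma \ref{lem:flow}(3), and the kernel is $\phi^y_{yu}(z)$. Suppose $(y|z)_e\le K$ on $B\times S$. For all but finitely many $y\in B$ there is a multiple $m\ge|u|$ of $L$ with $|y|-K-2L<m\le|y|-K-L$. For $z\in S$ we have $(e|z)_y\ge|y|-K$. So the chain from $z$ towards $y$ visits a point $v$ with $|v-y|=m$. This point satisfies $(v|e)_y\ge m-3\ka$, hence $|v|\le K+3L$. By the Markov property, $\phi^y_{yu}$ is on $S$ a combination of the functions $\phi^y_v$ with $|v|\le K+3L$. By Lemma \ref{lem:flow}(2) these range over a finite set independent of $y$.
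\end{proof}

\begin{lem}\label{lem:domega}
Let $\omega=\sum_i\alpha_i\otimes\alpha_i'\in\cR\otimes\cR$ vanish where $(x|z)_e>4\ka$. Then
$$d_\omega(x,z)=\sum_{y\in G}\omega(y^{-1}x,y^{-1}z)$$
is left-invariant, has finite rank and satisfies \eqref{H}.
\end{lem}
\begin{proof}
Invariance is clear. Put $n=(z|z')_x$. The term of index $y$ in the left side of \eqref{H} is
$$O(\theta^{(x|x')_y+(z|z')_y})=O(\theta^{\max\{|x-y|,n\}}).$$
It vanishes outside $\cT_{4\ka+1}(x,z)\cup\cT_{4\ka+1}(x,z')$. The sum is thus $O((1+n)\theta^n)$, which gives \eqref{H} with a larger $\theta$.

Let $B\times S$ be separated. Put $B'=\bigcup_{x\in B}\cT_{5\ka}(e,x)$ and define $S'$ likewise. By hyperbolicity, $B'\times S$ and $B\times S'$ are separated, and only points $y\in B'\cup S'$ contribute to $d_\omega$ on $B\times S$. As a function of $z\in S$, the sum over $y\in B'$ lies in the finite-dimensional span of the functions $\alpha_i'(y^{-1}\cdot)$, $y\in B'$. Symmetrically, the remaining sum lies in a finite-dimensional space of functions of $x\in B$.
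\end{proof}

\begin{prop}\label{prop:metric}
For $d_0\in\cM(G)$ and $\e>0$ there is a strongly hyperbolic metric $d\in\cM(G)$ of finite rank with $|d-d_0|\le\e d_0+C$.
\end{prop}
\begin{proof}
For a positive multiple $m$ of $L$, let $Z_m(z)$ be the first point of the ball $\{|v|\le m\}$ visited by the chain from $z$ towards $e$. Either $Z_m(z)=z$ or $(Z_m(z)|z)_e\ge m-L-2\ka$. As in \eqref{eq:chi}, Lemma \ref{lem:R} shows that each function $z\mapsto\mathbb P(Z_m(z)=v)$ is in $\cR$. Using independent chains, put
$$\omega_1(x,z)=\mathbb P\big[(Z_{2L}(x)|Z'_{2L}(z))_e\le2\ka\big].$$
This is a symmetric element of $\cR\otimes\cR$. By hyperbolicity it equals $1$ if $(x|z)_e=0$, and $0$ if $(x|z)_e>4\ka$. So $d_1=d_{\omega_1}$ satisfies $|x-z|\le d_1(x,z)\preceq1+|x-z|$, and it is coarsely additive.

We now change the speed of $d_1$. Let $h_{x,z}(r)$ be the largest value of $d_0(x,v)$ over the points $v$ of geodesics $[x,z]$ with $d_1(x,v)\le r$, or $0$ if there are none. By coarse additivity, $h_{x,z}$ is non-decreasing, $h_{x,z}(r+1)\simeq h_{x,z}(r)\preceq1+r$, and $h_{x,z}(r)\simeq d_0(x,z)$ for $r\ge d_1(x,z)$.

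Let $R$ be large; the implicit constants below do not depend on it. If $(z|z')_e\ge R$ then $h_{e,z}(R)\simeq h_{e,z'}(R)$. So for $m\ge R+2L$ the function
$$\alpha(z)=R^{-1}\,\mathbb E\,h_{e,Z_m(z)}(R)$$
is a non-negative element of $\cR$ with $R\alpha(z)\simeq h_{e,z}(R)$.

Fix $x,z$ and write $h=h_{x,z}$, $\ell=d_1(x,z)$ and $r_y=d_1(x,y)$. For $y\in\cT_{4\ka}(x,z)$, coarse additivity gives
$$R\alpha(y^{-1}z)\simeq h(r_y+R)-h(r_y).$$
For $v\in[x,z]$, the H\"older bound on $\omega_1$ gives
$$\sum_{y:\,r_y\le r_v}\omega_1(y^{-1}x,y^{-1}z)\simeq d_1(x,v)=r_v.$$
Indeed, replacing $z$ by $v$ changes the term of index $y$ by $O(\theta^{|y-v|})$, and only boundedly many terms of $d_1(x,v)$ are missing. The measure $\sum_y\omega_1(y^{-1}x,y^{-1}z)\Dir_{r_y}$ is therefore the image of Lebesgue measure on $[0,\ell]$ under a map of bounded displacement. Consequently
\begin{align*}
\sum_y\omega_1(y^{-1}x,y^{-1}z)\alpha(y^{-1}z)&=\frac1R\int_0^\ell\big(h(r+R)-h(r)\big)dr+O(\ell/R)\\
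&=d_0(x,z)+O(R+\ell/R).
\end{align*}
Take $\omega=\half\omega_1\cdot(\alpha\otimes\one+\one\otimes\alpha)$ with $R$ large. Then $d_\omega$ is symmetric and non-negative, and $|d_\omega-d_0|\le\e d_0+C$. We may assume $\e<1$.

By coarse additivity at the centre of a triangle, $d_\omega$ satisfies the triangle inequality up to a constant. Add a large constant off the diagonal and set the diagonal to zero. The result is a metric $d$ satisfying \eqref{H}. It has finite rank, since a separated rectangle meets the diagonal in a finite set. Lemma \ref{lem:H} concludes the proof.
\end{proof}

\section{The uniform structures}\label{sec:unif}

In Sections \ref{sec:unif}--\ref{sec:prop}, $d\in\cM(G)$ is strongly hyperbolic and of finite rank. For $t\in[0,\gd]$ put $k_y=e^{-td(y,\cdot)}$. Constants are independent of $t$ unless it appears as a subscript.

\subsection{Local algebras}
For a cell $c=(y,\phi)$, let $W_c$ be the complex span of the restrictions to $S_c$ of $\one$ and of the functions $d(x,\cdot)-d(y,\cdot)$, $x\in B_c$. This space of bounded functions is finite-dimensional because $d$ has finite rank. Since there are finitely many orbits of cells, \eqref{H} gives
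\begin{equation}\label{eq:W}
|w(z)-w(z')|\preceq\|w\|_\infty\,\theta^{(z|z')_y}\qquad(w\in W_c,\ z,z'\in S_c).
\end{equation}
By \eqref{eq:sub}, $W_c$ restricts into $W_{c'}$ for every subcell $c'$.

Let $0<r\le\half$. For a function $\psi$ on $S_c$, let $\|\psi\|_{c,r}$ be the infimum of $\sum|a_j|$ over the expansions $\psi=\sum a_j\Pi_j$, where each $\Pi_j$ is a finite, possibly empty, product of elements of $W_c$ of sup norm at most $r$. This is a Banach algebra norm. It dominates the sup norm, and $\|w\|_{c,r}\le\|w\|_\infty/r$ on $W_c$. Write $\|\cdot\|_c=\|\cdot\|_{c,1/2}$. The product $\phi\psi$ is always extended by zero to $G$.

\begin{lem}\label{lem:alg}
Let $\|\psi\|_c\le1$ and let $c'$ be a subcell of $c=(y,\phi)$ at $u$.
\begin{enumerate}
\item $\psi$ on $S_c$, and $\phi\psi$ on $G$, vary by $O(\theta^{(z|z')_y})$ between $z$ and $z'$.
\item $\|\psi\|_{c'}\le1$ and $\|\psi-\psi(u)\|_{c'}\preceq\theta^{|u-y|}$.
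\item $\|\psi\|_{c',r}\le1$ once $|u-y|$ exceeds a constant depending on $r$.
\item $\|k_y/k_u\|_{c',r}\preceq_r e^{-td(y,u)}$.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to treat $\psi=w_1\cdots w_n$ with $\|w_i\|_\infty\le\half$. Part (1) follows from \eqref{eq:W}, the boundedness of $n2^{-n}$ and Lemma \ref{lem:flow}(3). If $z'\notin S_c$, use $|\phi\psi(z)|\le|\phi(z)-\phi(z')|$.

Restriction decreases sup norms, so $\|\psi\|_{c'}\le1$. By \eqref{eq:sub} and \eqref{eq:W}, $\|w_i-w_i(u)\|_{c',r}\le\tau$ with $\tau=C\theta^{|u-y|}/r$. If $\tau\le\frac14$, expanding the product gives
$$\|\psi\|_{c',r}\le(\tfrac34)^n,\qquad\|\psi-\psi(u)\|_{c',r}\le(\tfrac12+\tau)^n-2^{-n}\preceq\tau.$$
This proves (3), and (2) when $|u-y|$ is large. Otherwise use $\|\psi-\psi(u)\|_{c'}\le2$.

Finally $k_y/k_u=e^{-td(y,u)}e^{2t\langle y,\cdot\rangle_u}$. Since $y\in B_{c'}$, the function $\langle y,\cdot\rangle_u$ is in $W_{c'}$ and is uniformly bounded there. This gives (4).
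\end{proof}

The space $k_e\,\cC(\ol G)$ is invariant under translations and contains all the functions $k_y\phi\psi$ with $\|\psi\|_c<\infty$. Let $f$ be a continuous linear form on it, for instance a finitely supported measure on $G$. For a basepoint $o$ put
$$F_o(y)=\sup\big\{|f(k_y\phi\psi)|:\ c=(y,\phi)\text{ outgoing from }o,\ \|\psi\|_c\le1\big\}.$$
Choose equivariantly a basis of each $W_c$ consisting of functions of sup norm $\frac14$, and let $w_c^{\mathbf n}$ be the monomials in this basis. Define the quadratic form
$$\cE_o(f)=\sum_{c=(y,\phi):\ o\in B_c}\ \sum_{\mathbf n}|f(k_y\phi\,w_c^{\mathbf n})|^2\in[0,\infty].$$
It satisfies $\cE_{go}(gf)=\cE_o(f)$.

\begin{lem}\label{lem:hilb}
$\cE_o(f)\asymp\|F_o\|^2_{\ell^2(G)}$.
\end{lem}
\begin{proof}
The bound $\preceq$ holds because $\|w_c^{\mathbf n}\|_c\le2^{-|\mathbf n|}$, and both $\dim W_c$ and the number of cells at $y$ are bounded.

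For the converse, fix $r$ so small that the $r$-ball of each $W_c$ lies in the absolutely convex hull of its basis. Then
$$|f(k_y\phi\psi)|\le\|\psi\|_{c,r}\,\sup_{\mathbf n}|f(k_y\phi\,w_c^{\mathbf n})|.$$
Let $c=(y,\phi)$ be outgoing from $o$. Iterating \eqref{eq:refine} a fixed number of times writes $\phi$ as a bounded combination of subcells based near $y$, each of which is a point or is far enough from $y$ for Lemma \ref{lem:alg}(3). They are outgoing from $o$ by \eqref{eq:sub}. By Lemma \ref{lem:alg}(3) and (4), $F_o(y)^2$ is bounded by a constant times the part of $\cE_o(f)$ coming from cells near $y$. Sum over $y$.
\end{proof}

\subsection{Change of basepoint}
The next lemma controls an arbitrary cell by cells outgoing from $o$.

\begin{lem}\label{lem:key}
There is a constant $K$ with the following property. Put
$$E_o(y)=\sum_{u\in\cT_K(y,o)}\theta^{|u-y|}F_o(u).$$
Let $c=(y,\phi)$ be any cell and let $\|\psi\|_c\le1$. Then:
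\begin{enumerate}
\item $|f(k_y\phi\psi)|\preceq\sum_{u\in S_c\cap\cT_K(y,o)}e^{-td(y,u)}F_o(u)$;
\item $|f(k_y\phi\psi)|\preceq|f(k_a)|+E_o(y)$ for some $a$ with $|a-y|\le K$;
\item if $\phi=\one$ and $\psi(o)=0$, then $|f(k_y\psi)|\preceq E_o(y)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $c$ is outgoing from $o$, the term $u=y$ gives all three bounds. Otherwise write $\phi=\phi^a_y$ with $|a-y|\preceq1$, taking $a=y$ if $\phi=\one$. By \eqref{eq:out}, $y\in N=\cT_{3\ka}(a,o)$, so \eqref{eq:chi} applies. The cells occurring in the $\chi_v$ are outgoing from $o$, and they are based in $\cT_K(y,o)$ for a suitable constant $K$. When $v\in S_c$ they are subcells of $c$. Hence (1) follows from \eqref{eq:chi} and Lemma \ref{lem:alg}(2) and (4).

Next put $\tilde\psi=\psi k_y/k_a$ and $\Psi=\phi\tilde\psi$. Then $k_y\phi\psi=k_a\Psi$, and $\|\tilde\psi\|_c\preceq1$ because $a\in B_c$. By \eqref{eq:chi},
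$$\Psi-\Psi(o)=\sum_{v\in N}\chi_v\cdot\big[\phi(v)\big(\tilde\psi-\tilde\psi(v)\big)+\Psi(v)-\Psi(o)\big],$$
where the first term in the bracket is omitted if $v\notin S_c$. We have $(v|o)_y\ge|v-y|-K$. So by Lemma \ref{lem:alg}(1) and (2), the bracket has norm $O(\theta^{|v-y|})$ on each cell of $\chi_v$. These cells are subcells of $(a,\one)$, so Lemma \ref{lem:alg}(4) applies to $k_a$. We obtain
$$|f(k_a\Psi)-\Psi(o)f(k_a)|\preceq E_o(y).$$
This proves (2) and (3).
\end{proof}

For $t>0$ define, with the weighting used for trees in \cite{PS},
$$\|f\|_{t,o}^2=|f(k_o)|^2+t\,\cE_o(f).$$

\begin{prop}\label{prop:main}
There is $M$ such that $\|f\|_{t,o'}\le M\|f\|_{t,o}$ for all $o,o'\in G$, all $0<t\le\gd$ and all $f$. If $t=0$ and $f(\one)=0$, then $\cE_{o'}(f)\le M^2\cE_o(f)$.
\end{prop}
\begin{proof}
Let $\cT=\cT_{4\ka}(o,o')$, and suppose first that $y\notin\cT$. If $c$ is a cell at $y$ outgoing from $o'$ and $u\in S_c$, hyperbolicity gives $(o|u)_y\le4\ka$. If also $u\in\cT_K(y,o)$, then $|u-y|=(o|u)_y+(y|o)_u\le K+4\ka$. Lemma \ref{lem:key}(1) yields
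\begin{equation}\label{eq:far}
F_{o'}(y)\preceq\tilde F_o(y):=\sum_{|u-y|\le K+4\ka}F_o(u)\qquad(y\notin\cT).
\end{equation}

Now let $\cT'=\cT_{K+4\ka}(o,o')$. For $y\in\cT'$ the tube $\cT_K(y,o)$ lies in $\cT_{2K+4\ka}(o,o')$. Tubes have linear growth, so Schur's test gives $\sum_{y\in\cT'}E_o(y)^2\preceq\|F_o\|_2^2$. Using Lemma \ref{lem:key}(2) on $\cT$ and \eqref{eq:far} elsewhere, we get
\begin{equation}\label{eq:near}
\|F_{o'}\|_2^2\preceq\|F_o\|_2^2+\sum_{a\in\cT'}|f(k_a)|^2.
\end{equation}
If $t=0$ then $k_a=\one$, and the last assertion follows from Lemma \ref{lem:hilb}.

Let $t>0$ and $a\in\cT'$. A geodesic $a=y_0,\dots,y_n=o$ lies in $\cT'$. The function
$$w_i=d(y_i,\cdot)-d(y_{i+1},\cdot)-d(y_i,o)+d(y_{i+1},o)$$
belongs to $W_{(y_i,\one)}$, is uniformly bounded, and vanishes at $o$. So $\psi_i=e^{tw_i}-1$ has norm $O(t)$ and vanishes at $o$. Telescoping gives
$$k_a=e^{-td(a,o)}k_o-\sum_{i<n}e^{-t(d(a,o)-d(y_i,o))}k_{y_i}\psi_i.$$
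By coarse additivity and Lemma \ref{lem:key}(3), there is $\gamma>0$ such that
$$|f(k_a)|\preceq e^{-\gamma t|a-o|}|f(k_o)|+t\sum_{y\in\cT'}e^{-\gamma t|a-y|}E_o(y).$$
Linear growth gives $\sum_{y\in\cT'}e^{-\gamma t|a-y|}\preceq1/t$. Schur's test, and the Cauchy--Schwarz inequality for $a=o'$, now give
$$\sum_{a\in\cT'}|f(k_a)|^2\preceq t^{-1}|f(k_o)|^2+\|F_o\|_2^2,\qquad|f(k_{o'})|^2\preceq|f(k_o)|^2+t\|F_o\|_2^2.$$
Combine these with \eqref{eq:near} and Lemma \ref{lem:hilb}.
\end{proof}

\subsection{The proper cocycle}

\begin{proof}[Proof of Theorem 3]
Take $t=0$. For $f=\Dir_g$ we have $F_e\le1$, and $F_e$ is supported in $\cT_{3\ka}(e,g)$. So $\cE_e$ is finite on finitely supported measures. It is definite because the $(y,\one_y)$ are cells. Complete the space of such measures of total mass zero for $\cE_e$. Since $\cE_e(gf)=\cE_{g^{-1}}(f)$, Proposition \ref{prop:main} shows that translations act on this Hilbert space with norm at most $M$.

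The cocycle $b(g)=\Dir_g-\Dir_e$ satisfies $\cE_e(b(g))\preceq|g|$ by the support bound. Conversely, let $L\le jL\le|g|-L$. The cells $(y,\phi^e_y)$ with $|y|=jL$ are outgoing from $e$, and their functions vanish at $e$. Their values at $g$ add up to $1$, and boundedly many of these values are non-zero. Each such $j$ therefore contributes a definite amount to $\cE_e(b(g))$. Also $\cE_e(b(g))\ge1$ for $g\ne e$. Hence $\cE_e(b(g))\asymp|g|$.
\end{proof}

This proof does not need the metric $d$: when $t=0$ one may take $W_c=\BC$ throughout.

\begin{rem}
For $t>0$, complete the finitely supported measures for $\|\cdot\|_{t,e}$. We get representations bounded by $M$, in which $\|\Dir_e\|_{t,e}\ge1$ and $\|\Dir_g-\Dir_e\|_{t,e}\to0$ as $t\to0$. They have no non-zero invariant vectors, because the functions $k_y\phi w_c^{\mathbf n}$ tend to zero at infinity and separate the points of the completion. This proves \cite[Conjecture 1]{BS}, with a single bound for all the representations.
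\end{rem}

\subsection{Homogeneous functions}
Let $\half<s<1$ and $t=(1-s)\gd$. For $\vp\in\cF_s$ define $f_\vp(k_eh)=\int\vp h\,d\mu$, where $h\in\cC(\ol G)$. The formula for the adjoint of $\pi_s(g)$ gives $gf_\vp=f_{\pi_s(g)\vp}$. If $c$ is a cell at $y$ outgoing from $e$, the boundary points of $S_c$ have measure $O(e^{-\gd d(e,y)})$ by \eqref{eq:shadow}. Since $k_y/k_e\le e^{td(e,y)}$, the form $f_\vp$ satisfies
$$F_e(y)\preceq\|\vp\|_\infty e^{-s\gd d(e,y)}.$$
This is square summable because $s>\half$. Let $H_s$ be the separated completion of $\cF_s$ for $\|f_\vp\|_{t,e}$. By Proposition \ref{prop:main}, $\pi_s$ is bounded by $M$ on $H_s$. As $|f(k_e)|\le F_e(e)$, we have $\|f\|_{t,e}\asymp_t\|F_e\|_2$.

\begin{lem}\label{lem:Q}
The form $Q_s$ is bounded on $H_s$.
\end{lem}
\begin{proof}
Write $\phi_u=\phi^e_u$, extended continuously to $\dd G$, and index the data of the cell $(u,\phi_u)$ by $u$. On $\dd G\times\dd G$ put
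$$\Theta_j=\sum_{|u|=|v|=jL,\ |u-v|\le L}\phi_u\otimes\phi_v.$$
Then $\Theta_0=1$, and $\Theta_j(\xi,\eta)=0$ for large $j$ if $\xi\ne\eta$. Point functions vanish on $\dd G$, so \eqref{eq:refine} gives
$$\Theta_j-\Theta_{j+1}=\sum_{|u|=|v|=(j+1)L}a_{uv}\,\phi_u\otimes\phi_v.$$
Here $a_{uv}$ is the probability that independent successors of $u$ and $v$ are $L$-close, minus $1$ if $|u-v|\le L$. If $|u-v|\le L$, any two successors have Gromov product at least $jL-3\ka$, so they are $6\ka$-close and $a_{uv}=0$. Thus $\sum a_{uv}\phi_u\otimes\phi_v=1$ off the diagonal, where $0\le a_{uv}\le1$ and the sum runs over pairs with $|u|=|v|$ and $L<|u-v|\le7L$.

For such a pair $(e|v)_u=(e|u)_v>5\ka$, so $u\in B_v$ by \eqref{eq:out}. Every $z\in S_v$ then has $(v|z)_u\ge7\ka$, hence $(e|z)_u>4\ka$ and $z\in B_u$. So $S_v\subset B_u$, and likewise $S_u\subset B_v$. It follows that the kernel
$$\Delta(x,z)=d(x,z)-d(u,x)-d(v,z)$$
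on $S_u\times S_v$ lies in $W_u\otimes W_v$. These pairs of cells fall into finitely many orbits. The exponential series therefore gives $e^{-t\Delta}=\sum_i\psi_i\otimes\psi_i'$ with $\sum_i\|\psi_i\|_u\|\psi_i'\|_v\preceq1$. Finally,
$$e^{2t\langle x,z\rangle_e}=\frac{k_u(x)}{k_e(x)}\,\frac{k_v(z)}{k_e(z)}\,e^{-t\Delta(x,z)}.$$
Let $F_e$ and $F_e'$ correspond to $f_\vp$ and $f_{\vp'}$. The spaces $W_c$ are stable under conjugation, so
\[|Q_s(\vp,\vp')|\preceq\sum_{|u-v|\le7L}F_e(u)F'_e(v)\preceq\|F_e\|_2\|F_e'\|_2.\qedhere\]
\end{proof}

We use the following form of the Heinz inequality.

\begin{lem}\label{lem:heinz}
Let $A$ be a bounded self-adjoint operator, and let $T,T'$ have norm at most $M$ and satisfy $AT=T'^*A$. Then $(|A|Tv,Tv)\le M^2(|A|v,v)$ for all $v$.
\end{lem}
\begin{proof}
Put $P=(A^2+\tau)^{1/2}$ with $\tau>0$. Since $\|ATv\|\le M\|Av\|$, we have $\|PTP^{-1}\|\le M$. The number $\|P^{1/2}TP^{-1/2}\|^2$ is the spectral radius of $P^{-1/2}T^*PTP^{-1/2}$. This operator is similar to $T^*PTP^{-1}$, whose norm is at most $M^2$. Let $\tau\to0$.
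\end{proof}

\begin{proof}[Proof of Theorem 1]
Take $d$ from Proposition \ref{prop:metric}. By Lemma \ref{lem:Q}, $Q_s(v,w)=(Av,w)_{H_s}$ with $A$ bounded and self-adjoint. Give $\cF_s$ the seminorm $(|A|\vp,\vp)^{1/2}_{H_s}$. Invariance of $Q_s$ reads $A\pi_s(g)=\pi_s(g^{-1})^*A$, so Lemma \ref{lem:heinz} gives (1). For (2), let $J_s$ be induced by the sign of $A$.
\end{proof}

\section{Analysis of matrix coefficients}\label{sec:coef}

We follow the averaging method of \cite{BM,Bou,BP}. Throughout this section $\half<s<1$ and $t=(1-s)\gd$.

\begin{lem}\label{lem:avg}
If $|a_g|\le1$, then $\|\sum_{g\in A_n}a_g\pi_s(g)\|_{\cH_s\to\cH_s}\preceq_s e^{s\gd n}$.
\end{lem}
\begin{proof}
The adjoint of this operator for $Q_s$ has the same form. By Lemma \ref{lem:heinz} it suffices to prove the bound on $H_s$. The value at $y$ of the function $F_e$ attached to $gf$ is $F_{g^{-1}}(g^{-1}y)$.

If $y\notin\cT_{4\ka}(e,g)$, this value is $O(\tilde F_e(g^{-1}y))$ by \eqref{eq:far}. After summing over $g$, these terms have $\ell^2$ norm at most $C\|\lambda_G(\one_{A_n})\|\,\|F_e\|_2\preceq ne^{\gd n/2}\|F_e\|_2$.

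If $y\in\cT_{4\ka}(e,g)$, Lemma \ref{lem:key}(1) bounds the value by $C\sum_ue^{-td(y,gu)}F_e(u)$, where $gu\in\cT_K(y,g)$. For these terms $d(y,gu)\simeq m:=n-d(e,y)-d(e,u)$. Given $y$ and $u$, there are $O(e^{\gd m})$ such elements $g$. So these terms are dominated by applying to $F_e$ the kernel
$$Ce^{(\gd-t)m}=Ce^{s\gd n}\,e^{-s\gd d(e,y)}\,e^{-s\gd d(e,u)}.$$
Its Hilbert--Schmidt norm is $O_s(e^{s\gd n})$.
\end{proof}

\begin{prop}\label{prop:equi}
For $h,h'\in\cC(\ol G)$, the operators
$$\sum_g\nu_n(g)\,e^{td(e,g)}\,h(g)\ol{h'(g^{-1})}\,\pi_s(g)$$
converge weakly on $\cH_s$ to $v\mapsto Q_s(v,h'|_{\dd G})\,h|_{\dd G}$.
\end{prop}
\begin{proof}
They are uniformly bounded by Lemma \ref{lem:avg}. By Theorem 1(2), it suffices to test them with $Q_s$ on $\vp,\vp'\in\cF_s$. We have
\begin{equation}\label{eq:mass}
e^{td(e,g)}\int\pi_s(g)\vp\,d\mu=\cI_s\vp(g^{-1}).
\end{equation}
Applied to $|\vp|$, this bounds the total variation of the measures $e^{td(e,g)}\pi_s(g)\vp\,d\mu$. Their densities are $O(e^{(1-2s)\gd d(e,g)}e^{2s\gd\langle g,\cdot\rangle_e})$, so they concentrate at $\xi$ when $g\to\xi$. Integrating $\ol{\cI_s\vp'}$ against them gives
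$$e^{td(e,g)}Q_s(\pi_s(g)\vp,\vp')-\cI_s\vp(g^{-1})\,\ol{\cI_s\vp'(g)}\longrightarrow0\qquad(g\to\infty).$$
By equidistribution of $\nu_n$, the averages tend to $Q_s(\vp,h')Q_s(h,\vp')$.
\end{proof}

\section{Properties of the complementary series}\label{sec:prop}

\begin{proof}[Proof of Theorem 2]
The operator $\cI_s$ identifies $\cH_s$ with $\cH_{1-s}$, so we may assume $s,s'\ge\half$.

(1) The case $s=\half$ was recalled in Subsection \ref{sub:PS}, and $s=1$ is trivial. Otherwise let $v\neq0$ belong to a closed invariant subspace. Choose $h'$ with $Q_s(v,h')\ne0$. By Proposition \ref{prop:equi} the subspace contains every $h\in\cF_s$, so it is all of $\cH_s$.

(2) and (3). Since $\cI_s\one\ge1$, \eqref{eq:mass} gives $Q_s(\pi_s(g)\one,\one)\ge e^{-td(e,g)}$. With Lemma \ref{lem:avg} this yields
$$\|\pi_s(\one_{A_n})\|\asymp_se^{s\gd n}\qquad(\tfrac12<s\le1).$$
On the other hand $\|\pi_\half(\one_{A_n})\|\le\|\lambda_G(\one_{A_n})\|\preceq ne^{\gd n/2}$. The growth rate is invariant under similarity, which proves (2). It exceeds that of $\lambda_G$ when $s>\half$, which proves (3).

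(4) On $(\half,1]$ use dominated convergence. As $s\to\half$, consider the probabilities $Q_s(\one,\one)^{-1}e^{2t\langle\xi,\eta\rangle_e}d\mu(\xi)d\mu(\eta)$. Since $\cI_s\one\asymp(2s-1)^{-1}$, they concentrate on the diagonal and their marginals have uniformly bounded densities. Every limit point of $Q_s/Q_s(\one,\one)$ is thus a form $\int\vp\ol{\vp'}h\,d\mu$ with $h$ bounded and of integral $1$. Since $\pi_s(g)\vp\to\pi_\half(g)\vp$ uniformly, this form is $\pi_\half$-invariant. So $h$ is $G$-invariant, and $h=1$ by ergodicity.
\end{proof}

\section{Prescribed metrics}\label{sec:given}

\subsection{Positivity near the boundary representation}
We use an almost orthogonality argument in the spirit of \cite{GSV}.

\begin{proof}[Proof of Theorem 4(1)]
The metric $\rho=e^{-\beta\langle\cdot,\cdot\rangle_e}\le1$ makes $\mu$ Ahlfors regular of dimension $D=\gd/\beta$. The kernel of $\cI_s$ is $\rho^{\sigma-D}$ with $\sigma=(2s-1)D$. By Christ's theorem \cite{Chr}, there are $b,\alpha\in(0,1)$ and nested partitions $\mathcal P_j$, $j\ge0$, of $\dd G$ modulo null sets, into sets of diameter $O(b^j)$, such that
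$$\mu\{\xi\in P:\rho(\xi,P^c)\le b^n\}\preceq b^{\alpha(n-j)}\mu(P)\qquad(P\in\mathcal P_j,\ n\ge j).$$
Let $\mathbb E_j$ be the conditional expectations. For $\vp\in L^2(\mu)$ put $\vp_0=\mathbb E_0\vp$ and $\vp_j=\mathbb E_j\vp-\mathbb E_{j-1}\vp$.

Up to a positive factor, $\rho^{\sigma-D}=\int_0^\infty r^{\sigma-D}(1-\rho/r)_+\,dr/r$. Cutting the integral at $b,b^2,\dots$ writes it as $\sum_{n\ge0}b^{n\sigma}T_n$. The kernels $T_n$ are symmetric, non-negative and supported in $\{\rho\le b^n\}$. Uniformly for $\sigma\le D/2$, they are $O(b^{-nD})$, have Lipschitz constant $O(b^{-n(D+1)})$, and satisfy $T_n\one\ge\gamma$ for some $\gamma>0$.

For $j>n$, the function $\vp_j$ has mean zero on each set of $\mathcal P_{j-1}$, so Schur's test gives $\|T_n\vp_j\|\preceq b^{j-n}\|\vp_j\|$. For $j\le n$, it is constant on each set of $\mathcal P_j$, so
$$\iint T_n(\xi,\eta)|\vp_j(\xi)-\vp_j(\eta)|^2\,d\mu\,d\mu\preceq b^{\alpha(n-j)}\|\vp_j\|^2.$$
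Put $a_n=\sum_jb^{\alpha|n-j|/2}\|\vp_j\|$, $v=\mathbb E_n\vp$ and $w=\vp-v$. We have
$$(T_nv,v)=\int|v|^2\,T_n\one\,d\mu-\half\iint T_n(\xi,\eta)|v(\xi)-v(\eta)|^2d\mu\,d\mu\ge\gamma\|v\|^2-Ca_n^2.$$
Also $|(T_nw,v)|\preceq a_n\|v\|$ and $|(T_nw,w)|\preceq\sum_{j,k>n}b^{\max(j,k)-n}\|\vp_j\|\|\vp_k\|\preceq a_n^2$. Hence $(T_n\vp,\vp)\ge\frac\gamma2\|\mathbb E_n\vp\|^2-Ca_n^2$. Summing over $n$ and using Young's inequality, we get for $\sigma\le\min\{\alpha,D\}/2$
$$\sum_nb^{n\sigma}(T_n\vp,\vp)\ge\Big(\frac{\gamma}{2(1-b^\sigma)}-C\Big)\sum_jb^{j\sigma}\|\vp_j\|^2,$$
with $C$ independent of $\sigma$. The first factor is positive for small $\sigma$.
\end{proof}

\subsection{Failure near the trivial representation}

\begin{proof}[Proof of Theorem 4(2)]
We make the Gromov product oscillate more than a uniformly bounded representation allows.

\emph{Step 1: a family of geodesics.}
Let $(X,\mathfrak g)$ be the hyperbolic space of the form $x_1^2+\dots+x_{19}^2-\sqrt2x_0^2$, scaled to curvature $-4$. Let $G$ be a torsion-free subgroup of finite index in its orthogonal group over $\mathbb Z[\sqrt2]$, acting as a cocompact lattice in $SO(19,1)$. Choose complementary subspaces $V_1,V_2$ of signature $(9,1)$ defined over $\mathbb Q(\sqrt2)$. The corresponding totally geodesic subspaces $Y_1,Y_2\subset X$ have compact images in $G\backslash X$.

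For almost every $(\xi_0,\eta_0)\in\dd Y_1\times\dd Y_2$, the geodesic $\gamma_0$ joining them has trivial stabilizer and lies in no translate of $Y_1$ or $Y_2$. So we can choose $o\in\gamma_0$ outside $GY_1\cup GY_2$ and outside the other translates of $\gamma_0$. The ends of $\gamma_0$ are asymptotic to $Y_1$ and $Y_2$. Hence $\gamma_0\cup Y_1\cup Y_2$ is at distance more than $4r$ from $Go\setminus\{o\}$, for some $r>0$. Let $\Omega$ be the ball of radius $r$ about $o$.

Choose small closed coordinate balls $U_i\subset\dd Y_i$ about $\xi_0$ and $\eta_0$, and identify them with balls of $\BR^8$. For $(\xi,\eta)\in U=U_1\times U_2$, the sides of the triangle $(o,\xi,\eta)$ then stay within $r$ of $\gamma_0\cup Y_1\cup Y_2$, and the line $\gamma_{\xi\eta}$ passes close to $o$. In the hyperboloid model, the components in $V_1\oplus V_2$ of a point of $\gamma_{\xi\eta}$ are null vectors representing $\xi$ and $\eta$. So $(\xi,\eta,\tau)\mapsto\gamma_{\xi\eta}(\tau)$ is an embedding.

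For $u$ supported in $\Omega$, put $\mathfrak g_u=e^{2u}\mathfrak g$. Let $\tilde{\mathfrak g}_u$ be the $G$-invariant metric equal to $\mathfrak g_u$ on $\Omega$ and to $\mathfrak g$ outside $G\Omega$. Assume $\|u\|_{C^2}\le\e_0$ with $\e_0$ small. Both metrics are then CAT($-1$), and their geodesics stay within $r$ of those of $\mathfrak g$. The sides of our triangles avoid the other translates of $\Omega$. So the two metrics have the same triangles and the same Gromov product $\langle\xi,\eta\rangle^u_o$ on $U$. Geodesics have bounded length inside $\Omega$, so this product is Lipschitz in $u$ for the sup norm.

The metric $\mathfrak g_u$ equals $\mathfrak g$ outside $\Omega$. For smooth $u$, its lines $\gamma_{\xi\eta}$ and the product $\langle\xi,\eta\rangle^u_o$ therefore depend smoothly on $(\xi,\eta)$. Near $\Omega$ the map $(\xi,\eta,\tau)\mapsto\gamma_{\xi\eta}(\tau)$ is $C^1$-close to the unperturbed one, so it is still an embedding. Given a smooth $h$ on $U$, prescribe $v$ on the image of this map as $h$ times a bump function of $\tau$, and extend it through a tubular neighbourhood. This gives a smooth $v$ supported in $\Omega$ with
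$$\int_{\gamma_{\xi\eta}}v=h(\xi,\eta),\qquad\|v\|_{C^i}\preceq_u\|h\|_{C^i}\quad(i\le2).$$

\emph{Step 2: an oscillating metric.}
For small $v$, the distances of $\mathfrak g_{u+v}$ and $\mathfrak g_u$ satisfy
$$d_{u+v}(x,z)=d_u(x,z)+\int_{[x,z]}v+O\big(\|v\|_{C^1}\|v\|_\infty^{1/2}\big).$$
The upper bound comes from the old geodesic. For the lower bound, the new geodesic has $\mathfrak g_u$-length $d_u(x,z)+O(\|v\|_\infty)$. By CAT($-1$) comparison it follows the old one within $O(\|v\|_\infty^{1/2})$ in arclength parametrization, so the two integrals of $v$ differ by the stated error.

Fix a smooth product function $\chi(\xi,\eta)\ge0$ of integral $1$ supported in the interior of $U$, and put
$$\mathcal J_\Lambda(K)=\iint K(\xi,\eta)\chi(\xi,\eta)e^{i\Lambda\xi\cdot\eta}d\xi\,d\eta.$$
For Hilbert-valued functions $P,P'$, Plancherel's theorem in $\BR^8$ gives
\begin{equation}\label{eq:planch}
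\big|\mathcal J_\Lambda\big((P(\xi),P'(\eta))\big)\big|\preceq\Lambda^{-4}\|P\|_\infty\|P'\|_\infty.
\end{equation}
Let $K_u=e^{2t\langle\cdot,\cdot\rangle_o^u}$ with $t\in[0,1]$. Take $h=\Lambda^{-3}\cos(\Lambda\xi\cdot\eta)$ and the corresponding $v$, so that $\|v\|_{C^i}\preceq_u\Lambda^{i-3}$. The distance formula gives
$$K_{u+v}=K_u\cdot\big(1+ta(\xi)+ta'(\eta)-th\big)+O_u(\Lambda^{-7/2}),$$
where $a,a'$ are the integrals of $v$ along the rays from $o$. The smooth kernel $K_u$ is an absolutely convergent sum of products of functions of one variable. So \eqref{eq:planch} shows that $\mathcal J_\Lambda(K_u(1+ta+ta'))$ and $\mathcal J_{2\Lambda}(K_u)$ are $O_u(\Lambda^{-4})$. Since $\mathcal J_0(K_u)\ge1$,
$$|\mathcal J_\Lambda(K_{u+v})|\ge\tfrac t2\Lambda^{-3}-O_u(\Lambda^{-7/2}),$$
uniformly in $t\in[0,1]$.

Starting from $u=0$, repeat this with $\Lambda_1,\Lambda_2,\dots$. Let them grow so fast that the $C^2$ norms of the perturbations sum to less than $\e_0$, and that the error at step $j$ and all later changes of the kernel total at most $\Lambda_j^{-3}/j$. The limit $u$ is of class $C^2$, and
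\begin{equation}\label{eq:osc}
\liminf_j\Lambda_j^3\,|\mathcal J_{\Lambda_j}(K_u)|\ge t/2\qquad(0\le t\le1).
\end{equation}

\emph{Step 3: the obstruction.}
Let $d$ be the orbit metric of $\tilde{\mathfrak g}_u$ at $o$, so that $\gd>2$. Let $0<t=(1-s)\gd<\frac18$ and put $\rho=e^{-\langle\cdot,\cdot\rangle_e}$ on $\ol G$. Since $2t+1<\gd$, the triangle inequality for $\rho$ and \eqref{eq:shadow} give $|\cI_s\one(x)-\cI_s\one(x')|\preceq\rho(x,x')$.

The two functions in the theorem are $\Phi(g)=\int\pi_s(g)\one\cdot\psi\,d\mu$ with $\psi=\one$ or $\psi=\cI_s\one$. Replace $\psi$ by the constant $\psi(g)$. By \eqref{eq:shadow}, the error is at most
$$Ce^{-s\gd d(e,g)}\int\rho(g,\xi)^{1-2s\gd}d\mu(\xi)\preceq e^{-(t+1)d(e,g)}.$$
With \eqref{eq:mass} this gives
$$\Phi(g)=e^{-td(e,g)}\big[\psi(g)\,\cI_s\one(g^{-1})+O(e^{-d(e,g)})\big].$$
For $(\xi,\eta)\in U$, choose measurably $x=x(\xi)$ and $z=z(\eta)$ in $G$ whose orbit points are near the points at distance $n$ on the rays from $o$ to $\xi$ and $\eta$. The product $\langle x,z\rangle_e$ is bounded. So $\rho(x,\xi)$, $\rho(z,\eta)$, $\rho(x^{-1}z,x^{-1})$ and $\rho(z^{-1}x,z^{-1})$ are all $O(e^{-n})$. Therefore
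$$K_u(\xi,\eta)=\frac{e^{td(e,x)}}{\psi(x^{-1})}\,\frac{e^{td(e,z)}}{\cI_s\one(z^{-1})}\,\Phi(x^{-1}z)+O(e^{-n}).$$
If $\Phi$ were a coefficient of a uniformly bounded representation, $\Phi(x^{-1}z)$ would be the scalar product of two bounded vectors depending on $x$ and on $z$ respectively. Taking $e^n=\Lambda^4$ in \eqref{eq:planch} would then give $|\mathcal J_\Lambda(K_u)|\preceq\Lambda^{-4+8t}=o(\Lambda^{-3})$. This contradicts \eqref{eq:osc}.
\end{proof}

\end{document}
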